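\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand\RR{\mathbb R}
\newcommand\Sp{\mathbb S}
\newcommand\PP{\mathbb P}
\newcommand\del{\partial}
\newcommand\Scal{\mathcal S}
\newcommand\Bcal{\mathcal B}
\newcommand\Dcal{\mathcal D}
\newcommand\Vcal{\mathcal V}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\wh{\widehat}
\DeclareMathOperator\dv{div}
\DeclareMathOperator\Div{Div}
\DeclareMathOperator\artanh{artanh}

\begin{document}

\title[Expansion of isothermal relativistic fluids]
{Landau's Gaussian law and the fireball law\\ for entropy solutions of the relativistic Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\subsection*{Abstract}{\small
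We determine the late-time behavior of a relativistic perfect fluid with pressure $p=K\rho$ that expands into the vacuum in $d\geq1$ space dimensions. The results hold for every weak solution that obeys the second law of thermodynamics and has compactly supported data of finite energy. No symmetry, smallness, or regularity is assumed. For $K\leq 1/d$ we prove that only a finite amount of entropy is ever produced, and that the motion undergoes a transition at $K=1/(2d-1)$. Below this value, the entropy converges strongly to a Gaussian distribution in the rapidity, with explicit mean and variance. For $d=1$ this establishes the universality of the law predicted by Landau in 1953. Above this value, the entropy remains in a shell of bounded width whose Lorentz factor grows like an explicit power of time. For $d=3$ and $K=1/3$ this is the fireball law of Goodman and Paczy\'nski. At the threshold we obtain a weaker statement, with a variance of order $\ln\ln t$. The proof rests on a multiplier for the energy-momentum tensor built from a supersolution of the heat equation.
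}

\section{Introduction and main results}

\subsection{Purpose of this paper}

A bounded body of hot relativistic fluid is released into the vacuum. What does it look like at large times? We answer this question for the linear pressure law
$$
p=K\rho,\qquad 0<K<1,
$$
where the speed of light is $1$ and $\sqrt K$ is the sound speed.

Two predictions are classical. For a uniform slab initially at rest, Landau (1953) found that the distribution of the entropy in rapidity becomes Gaussian, and Khalatnikov (1954) solved this problem exactly by the hodograph method. Near its center the flow resembles the boost-invariant flow of Bjorken (1983). Beuf, Peschanski, and Saridakis (2008) studied a larger family of hodograph solutions and conjectured that their late-time entropy distributions essentially coincide. For a spherical ball of radiation, Goodman (1986) and Paczy\'nski (1986) found that the Lorentz factor grows linearly with the radius, and the fluid is expected to travel in a shell of constant width (Piran, Shemi, and Narayan, 1993). Zhdanov and Borshch (2005) constructed formal expansions of such shells for $K>1/5$ in spherical symmetry and $K>1/3$ in cylindrical symmetry. They suggested that these values separate different regimes. These analyses concern symmetric flows without shocks. However, shocks do form and create entropy, so it is not even clear a priori that the total entropy stays bounded.

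In one space dimension, global solutions with shocks were constructed by Smoller and Temple (1993) away from the vacuum, and by LeFloch and Yamazaki (2007) for large data that may have compact support. See Chen and Schrecker (2022) for other pressure laws. These works do not address the late-time behavior. In several dimensions, Serre (2018) derived a spacetime integrability estimate for weak solutions. Disconzi, Hu, and Luo (2026) described smooth, spherical, expanding flows of small density when the sound speed vanishes at the vacuum. For non-relativistic isothermal fluids, whose mass is conserved, Carles, Carrapatoso, and Hillairet (2018) established a Gaussian profile in the space variable.

Here we prove both predictions, and the transition between them, for arbitrary entropy solutions in any dimension.

\subsection{Relativistic fluid equations}

Let $g$ be the Minkowski metric on $\RR^{1+d}$, of signature $(-,+,\dots,+)$, and write $X\cdot Y=g(X,Y)$. The unknowns are the density $\rho\geq0$ and the future unit timelike vector $u=u^0(1,v)$. We set
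$$
q:=\frac1{1+K},\qquad D:=\frac K{1-K},\qquad \alpha:=(d-1)D,
$$
$$
T^{\mu\nu}:=\rho\big((1+K)u^\mu u^\nu+Kg^{\mu\nu}\big),\qquad S^\mu:=\rho^qu^\mu .
$$
The Euler equations and the second law read
\begin{equation}\label{euler}
\del_\mu T^{\mu\nu}=0,\qquad \del_\mu S^\mu\geq0 .
\end{equation}
Observe that $\alpha\leq1$ means $K\leq1/d$, while $\alpha<1/2$ means $K<1/(2d-1)$.

\begin{definition}[Entropy solutions]\label{def}
Let measurable data be given at a time $t_0$, with $\rho=0$ for $|x|>R$ and with energy $E:=\int T^{00}(t_0,x)\,dx\in(0,\infty)$. A measurable pair $(\rho,u)$ is an {\rm entropy solution} if $T^{00}\in L^1_{\rm loc}([t_0,\infty)\times\RR^d)$ and, for every test function $\varphi\geq0$,
$$
\iint T^{\mu\nu}\del_\mu\varphi\,dxdt+\int (T^{0\nu}\varphi)(t_0)\,dx=0,\qquad
\iint S^\mu\del_\mu\varphi\,dxdt+\int (S^0\varphi)(t_0)\,dx\leq0 .
$$
\end{definition}

For $d=1$ this class contains the compactly supported solutions of LeFloch and Yamazaki, since $-S^0$ is a convex entropy that vanishes at the vacuum.

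All times below are Lebesgue points of $t\mapsto(T,S)(t,\cdot)\in L^1$. The total entropy $\Scal(t):=\int S^0(t,x)\,dx$ is positive and non-decreasing, and we denote its limit by $\Scal_\infty$. We observe the fluid through the probability measure
$$
\PP_t:=S^0(t,x)\,dx/\Scal(t).
$$
For $d\geq2$ we write $x=r\omega$ with $\omega$ in the unit sphere $\Sp$, and the rapidity is $y:=\artanh|v|$. For $d=1$ we set $r:=x\in\RR$ and $y:=\artanh v$; then $\Sp$ is a point of mass one, and all angular terms are omitted.

\begin{theorem}[Total entropy production]\label{thm-ent}
If $K\leq1/d$, every entropy solution satisfies
$$
\Scal_\infty\leq C(d,K)\,\big(E\,R^{dK}\big)^{1/(1+K)}.
$$
\end{theorem}

Up to the constant, the right-hand side is the entropy of a uniform ball at rest with energy $E$ and radius $R$, so the bound is optimal. For $\alpha\leq1/2$ and $|r|<t$, with $t$ large, we set
$$
\Lambda(t):=\begin{cases}t^{1-2\alpha}/(1-2\alpha),&\alpha<1/2,\\ \ln t,&\alpha=1/2,\end{cases}
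\qquad L(t):=\ln\Lambda(t),
$$
$$
\eta:=\frac12\ln\frac{\Lambda(t+r)}{t-r},\qquad \xi_t:=\frac{\eta}{\sqrt{L(t)}},\qquad G(\xi):=\frac{e^{-\xi^2/(4D)}}{\sqrt{4\pi D}}.
$$
At each time, $x\mapsto(\xi_t,\omega)$ is a change of variables. Our main result is as follows.

\begin{theorem}[Gaussian law]\label{thm-gauss}
Let $K<1/(2d-1)$. For every entropy solution there is a non-negative function $m\in L^{1+K}(\Sp)$, of integral $\Scal_\infty$, such that the following hold as $t\to\infty$.
\begin{enumerate}
\item The density of the measure $S^0(t,x)\,dx$ in the variables $(\xi_t,\omega)$ converges to $G(\xi)\,m(\omega)$ strongly in $L^1(\RR\times\Sp)$.
\item The hyperbolic distance from $u$ to the radial unit vector of rapidity
$\artanh(r/t)-\frac12\ln(1-2\alpha)$ tends to zero in $\PP_t$-probability.
\item Under $\PP_t$, the variable $(y-\alpha\ln t)/\sqrt{\ln t}$ converges in law to a centered Gaussian of variance
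$$
\frac{2K\big(1-(2d-1)K\big)}{(1-K)^2}.
$$
\end{enumerate}
\end{theorem}

For $d=1$ this covers all sound speeds. The velocity approaches the Bjorken flow $v=x/t$, and the limit depends on the solution only through the number $\Scal_\infty$. For $K=1/3$ we recover Landau's distribution $\exp(-y^2/(2\ln t))$.

\begin{theorem}[Fireball law]\label{thm-shell}
Let $d\geq2$ and $1/(2d-1)<K\leq1/d$. For every entropy solution the following hold as $t\to\infty$.
\begin{enumerate}
\item The density of $S^0(t,x)\,dx$ in the variables $(t-r,\omega)$ converges weakly in $L^1(\RR\times\Sp)$ to a function of integral $\Scal_\infty$.
\item The variables $y-\alpha\ln t$ and $\ln\rho+(d-1)\frac{1+K}{1-K}\ln t$ are tight under $\PP_t$.
\end{enumerate}
If $v$ is parallel to $x$, these statements and Theorem~\ref{thm-ent} also hold for $1/d<K<1$.
\end{theorem}

Thus, for radiation in three dimensions, all but an arbitrarily small fraction of the entropy lies where $t-r=O(1)$, $u^0\simeq t$, and $\rho\simeq t^{-4}$.

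\begin{theorem}[Threshold]\label{thm-crit}
Let $d\geq2$ and $K=1/(2d-1)$. For every entropy solution, the variable $(y-\frac12\ln t)/\sqrt{\ln\ln t}$ is tight under $\PP_t$, and each of its limit laws has a density bounded by a multiple of $G$.
\end{theorem}

Two limitations should be stated. First, at the threshold we prove an exact Gaussian law for a weighted energy (Corollary~\ref{cor-slices}), but only the above domination for the entropy. Second, we do not construct entropy solutions when $d\geq2$. Instead, Section~\ref{sec-LF} constructs solutions in a weaker sense for all data, and shows that the entropy bound, the formation of the shell, and the Gaussian law for the weighted energy hold for them as well.

\subsection{Main ideas for the proof}

\begin{itemize}
\item {\sl Monotone energies.} A timelike field $X$ defines both an energy current and a comparison flow of temperature $1/|X|$. If the energy decreases and the comparison flow has bounded entropy, then so does the solution. This combines the relative entropy method (Dafermos, 1979; DiPerna, 1979) with the linearity of $T$ in $\rho$, which was also exploited by LeFloch and Yamazaki.
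\item {\sl Choice of the multiplier.} For $\alpha>1/2$ we use powers of $t\pm r$, in the spirit of Morawetz (1962) and Dafermos and Rodnianski (2010). For $\alpha\leq1/2$ we build $X$ from a supersolution of the heat equation in logarithmic null coordinates.
\item {\sl Identification of the profile.} Expansion acts as a friction, as it does in cosmology (Fajman, Oliynyk, and Wyatt, 2021), and friction leads to Darcy's law (Hsiao and Liu, 1992). We obtain this law in a weak form, and recognize the Gaussian through the equation of Stein (1972).
\item {\sl Absence of oscillations.} The Euler equations express the spacetime gradient of the density through velocity fluctuations. A weak-type version of an inequality of Ne\v cas (1966) then rules out small-scale oscillations, while larger angular scales no longer evolve. The second law extends the conclusion from one sequence of times to all times.
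\end{itemize}

\section{Basic properties of the model}

\subsection{Energy currents and entropy}

To a vector field $X$ we associate the current
$$
J[X]^\mu:=-T^{\mu\nu}X_\nu,\qquad \dv J[X]=-T^{\mu\nu}\del_\mu X_\nu .
$$
We have $J\cdot u=\rho\,u\cdot X$ and $J\cdot J=\rho^2\big(K^2X\cdot X-(1-K^2)(u\cdot X)^2\big)$. Hence $J$ is future timelike when $\rho>0$ and $X\neq0$ is future causal. Moreover $|T^{\mu\nu}|\leq T^{00}$ and $(S^0)^{1+K}\leq T^{00}$.

Testing the energy equation with $e^{-t}(t_1-t-|x-x_1|)_+$ shows that $\rho=0$ in every backward light cone whose base avoids the data. The solution is therefore supported in $|x|\leq R+t-t_0$. In particular $\Scal$ is non-decreasing.

\begin{lemma}[Comparison of energy and entropy]\label{lem-comp}
Let $X$ be future timelike, put $|X|:=\sqrt{-X\cdot X}$, and define
$$
\bar u:=X/|X|,\qquad\bar\rho:=|X|^{-(1+K)/K},\qquad\bar S:=\bar\rho^q\bar u=\bar\rho X,\qquad\Gamma:=-u\cdot\bar u .
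$$
For a future causal vector $n\neq0$, write $W_n:=-W\cdot n$ and $\lambda:=u_n/\bar u_n$. Then $\lambda+1/\lambda\leq2\Gamma$, and
\begin{equation}\label{comp}
S_n=Q^{-q}\,(J_n)^q\,(\bar S_n)^{1-q},\qquad Q:=\frac{(1+K)\Gamma\lambda-K}{\lambda^{1+K}}\geq1 .
\end{equation}
If $Q$ is bounded, so are $\Gamma$ and $|\ln\lambda|$. If $Q\to1$, then $\Gamma\to1$.
\end{lemma}

\begin{proof}
The identity follows from $J=|X|\rho\big((1+K)\Gamma u-K\bar u\big)$. In the rest frame of $\bar u$ we see that $|\lambda-\Gamma|\leq\sqrt{\Gamma^2-1}$, that is, $\lambda+1/\lambda\leq2\Gamma$. Hence
$$
Q\geq\tfrac{1+K}2\,\lambda^{1-K}+\tfrac{1-K}2\,\lambda^{-1-K}.
$$
The right-hand side has its unique minimum, equal to $1$, at $\lambda=1$, and tends to infinity as $\lambda\to0$ or $\infty$. Thus $Q$ controls $\lambda$, and then $\Gamma$ by its definition.
\end{proof}

\subsection{Radial multipliers}

Set $U:=t-r$ and $V:=t+r$, and write $W^U=W^0-W^r$ and $W^V=W^0+W^r$ for the null components of a vector. Let $b$ be the length of the angular part of $u$, so that $u^Uu^V=1+b^2$. Let $T^\perp$ be the trace of the angular part of $T$. Then
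\begin{equation}\label{null}
\begin{aligned}
&T^{UU}=(1+K)\rho\,(u^U)^2,\qquad T^{VV}=(1+K)\rho\,(u^V)^2,\\
&T^{UV}=\rho\big((1-K)(1+b^2)+2Kb^2\big),\\
&T^\perp=\rho\big((d-1)K+(1+K)b^2\big)=\alpha\,T^{UV}+(1-\alpha)(1+K)\rho b^2 .
\end{aligned}
\end{equation}

\begin{lemma}[Multiplier identity]\label{lem-mult}
Let $X=X^V\del_V+X^U\del_U$, with coefficients that are locally Lipschitz functions of $(U,V)$. Then, away from the axis $r=0$ when $d\geq2$,
\begin{equation}\label{mult}
\begin{aligned}
2\dv J={}&T^{VV}\del_VX^U+T^{UU}\del_UX^V+T^{UV}\Big(\del_UX^U+\del_VX^V-2\alpha\frac{X^V}V\Big)\\
&-2(1-\alpha)(1+K)\rho b^2\,\frac{X^V}V-T^\perp\,\frac Ur\Big(\frac{X^V}V-\frac{X^U}U\Big).
\end{aligned}
\end{equation}
If $d=1$, or if $X^V\geq X^U$, then with this expression of $\dv J$ we have
\begin{equation}\label{balance}
\int J^0(t)\,dx\leq\int J^0(t_0)\,dx+\int_{t_0}^t\!\int\dv J\,dxdt'.
\end{equation}
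\end{lemma}

\begin{proof}
We have $2J^\mu=T^{\mu V}X^U+T^{\mu U}X^V$ and $\del_\mu T^{\mu V}=-\del_\mu T^{\mu U}=T^\perp/r$. Formula \eqref{mult} follows from \eqref{null} and
$$
\frac{X^V-X^U}r=\frac{2X^V}V+\frac Ur\Big(\frac{X^V}V-\frac{X^U}U\Big).
$$
For $d\geq2$, multiply the radial component $X^r\geq0$ by $\min(1,r/\varepsilon)$, which makes $X$ locally Lipschitz in $(t,x)$. In the new divergence, the only terms whose coefficients are not locally bounded uniformly in $\varepsilon$ are
$$
-\varepsilon^{-1}T^{rr}X^r\,\mathbf 1_{r<\varepsilon}\qquad\text{and}\qquad -T^\perp X^r\min(1/r,1/\varepsilon).
$$
Both are non-positive. We discard the first and apply monotone convergence to the second.
\end{proof}

\section{Derivation of monotone energies}

\subsection{Admissible multipliers}

Let $R_*\geq1$ be a constant depending only on $d$ and $K$, to be chosen large. We translate time so that $t_0=R+R_*$. The solution is then supported in
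$$
\mathcal K:=\{U\geq R_*,\ V\geq R_*\},
$$
and all integrals are taken over this set. The translation does not affect the theorems. Indeed, $U$ and $V$ tend to infinity on bounded ranges of $\xi_t$, where the translation changes $\xi_t$ by a map that tends to the identity in $C^1$.

\begin{definition}
A smooth future timelike field $X=X^V\del_V+X^U\del_U$, defined for $(U,V)$ in $\mathcal K$, is {\rm admissible} if $X^V\geq X^U$ when $d\geq2$, the expression \eqref{mult} is non-positive, and $\sup_t\int\bar S^0(t)\,dx<\infty$.
\end{definition}

\begin{lemma}\label{lem-adm}
If an admissible field depending only on $d$ and $K$ exists, then the bound in Theorem~\ref{thm-ent} holds. Moreover, $\Gamma$ and $\ln(\rho/\bar\rho)$ are tight under $\PP_t$.
\end{lemma}

\begin{proof}
Set $\ell:=S^0/\bar S^0$. By \eqref{comp} and \eqref{balance},
\begin{equation}\label{weighted}
\int Q\,\ell^{1+K}\bar S^0\,dx=\int J^0(t)\,dx\leq\int J^0(t_0)\,dx\leq C(d,K,R)\,E .
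\end{equation}
H\"older's inequality gives $\Scal(t)\leq CE^q$ when $R=1$. The general case follows by a dilation of spacetime, which divides both $\Scal$ and $E$ by $R^d$.

By \eqref{weighted}, the sets $\{Q>n\}$, $\{\ell>n\}$, $\{\ell<1/n\}$ carry entropy $O(n^{-q})$, $O(n^{-K})$, $O(n^{-1})$, respectively. Since $(\rho/\bar\rho)^q=\ell/\lambda$, the tightness follows from Lemma~\ref{lem-comp}.
\end{proof}

\subsection{Fluids above the threshold}\label{sec-stiff}

We prove Theorem~\ref{thm-shell}, together with Theorem~\ref{thm-ent} for $\alpha>1/2$. If $1/2<\alpha\leq1$, we take
$$
X^V=V^{2\alpha}+\frac V{2\alpha-1},\qquad X^U=U .
$$
The first line of \eqref{mult} vanishes, and the second is non-positive. If $\alpha>1$ and $b=0$, we take $X^V=V^{2\alpha}$ and $X^U=U^{2\alpha}$. Then
$$
2\dv J=\alpha T^{UV}\Big(2U^{2\alpha-1}-\frac Ur\big(V^{2\alpha-1}-U^{2\alpha-1}\big)\Big)\leq0,
$$
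because $V^{2\alpha-1}-U^{2\alpha-1}\geq2rU^{2\alpha-2}$. In both cases $X^V\simeq t^{2\alpha}$ and $U\leq X^U\leq X^V$. Since $|X|^2=X^UX^V$ and $\alpha(1-K)/K=d-1$,
\begin{equation}\label{stiff}
r^{d-1}\bar S^0\leq r^{d-1}X^V(X^UX^V)^{-(1+K)/(2K)}\leq C\,U^{-(1+K)/(2K)} .
\end{equation}
This is integrable in $U$, so $X$ is admissible and Lemma~\ref{lem-adm} applies.

By \eqref{weighted}, \eqref{stiff}, and H\"older's inequality, the densities $r^{d-1}S^0(t)$ are uniformly integrable and tight in $(U,\omega)$. Where $U$ is bounded, the rapidity of $\bar u$ is $\alpha\ln t+O(1)$ and $\bar\rho\simeq t^{-\alpha(1+K)/K}$. This proves part (2).

For part (1), it remains to see that $\int\varphi(U,\omega)S^0(t)\,dx$ converges for each smooth $\varphi$ supported in some $\{U<n\}$. The measure $\dv S$ is finite. Testing it with $(n-U)_+$ gives $\iint_{U<n}S^U\,dxdt\leq n\Scal_\infty$. The angular part of $S$ has length at most $(S^US^V)^{1/2}$, so
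$$
|S^\mu\del_\mu\varphi|\leq C\big(S^U+r^{-2}S^V\big)\mathbf 1_{U<n}.
$$
This is integrable over $\{t>2n\}$. Thus $\dv(\varphi S)$ is a finite measure there, and the limit exists. \qed

\subsection{Fluids at or below the threshold}

Until the end of Section~\ref{sec-strong} we assume $\alpha\leq1/2$. We introduce
$$
A:=\ln\Lambda(V),\qquad B:=\ln U,\qquad\theta:=\frac{A+B}2,\qquad\eta=\frac{A-B}2,\qquad N:=V^{2\alpha-1}\Lambda(V).
$$
Thus $N=1/(1-2\alpha)$ if $\alpha<1/2$, and $N=\ln V$ if $\alpha=1/2$. We have $\del_A=NV\del_V$, $\del_B=U\del_U$, and
$$
dxdt=\Vcal\,d\theta d\eta d\omega,\qquad\Vcal:=r^{d-1}NUV=r^{d-1}V^{2\alpha}e^{2\theta}.
$$
In $\mathcal K$ we have $|\eta|\leq\theta$, and $\theta$ is as large as we wish if $R_*$ is large. With $z:=\eta\,\theta^{-3/5}$ and $\la z\ra:=\sqrt{1+z^2}$, define
$$
\Phi:=\frac12\ln(4\pi D\theta)+\theta^{1/5}\,\frac{\la z\ra-1}{2D}+\theta^{-1/10},\qquad
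a:=D\Phi_\eta=\frac\eta{2\theta\la z\ra}.
$$
The function $e^{-\Phi}$ is a heat kernel with thickened tails. Our multiplier is
\begin{equation}\label{X}
X:=F_+\del_A+F_-\del_B,\qquad F_\pm:=w\,e^{\pm a},\qquad w:=e^{K\Phi-(1-K)\theta}.
\end{equation}
We also set $\vartheta:=1-1/\la z\ra$, $M:=\theta^{-4/5}\vartheta^2$, and $c_0:=2^{1-d}$.

\begin{theorem}[The Gaussian multiplier]\label{thm-mult}
For $R_*$ large, the field \eqref{X} is admissible, and for some $c=c(d,K)>0$ and all states $(\rho,u)$,
\begin{equation}\label{diss}
\dv J\leq-c\,w\rho\,\big(M+\Gamma^2-1+Nb^2\big)\qquad\text{in }\mathcal K .
\end{equation}
The density $\bar s_t$ of $\bar S^0(t)\,dx$ in the variables $(\xi_t,\omega)$ converges to $c_0G(\xi)$ in $L^1(\RR\times\Sp)$.
\end{theorem}

In view of Lemma~\ref{lem-adm}, this will complete the proof of Theorem~\ref{thm-ent}.

\section{Technical estimates}

We first prove Theorem~\ref{thm-mult}, and then write the Euler equations in the new variables. Since $|z|\leq\theta^{2/5}$ in $\mathcal K$,
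\begin{equation}\label{sizes}
a=O(\theta^{-2/5}),\quad a_\eta=O(\theta^{-1}),\quad a_\theta=O(\theta^{-7/5}),\quad\Phi_\theta=O(\theta^{-4/5}\la z\ra)=O(\theta^{-2/5}).
\end{equation}

\begin{lemma}[Supersolution property]\label{lem-heat}
For large $\theta$,
$$
H:=D\Phi_{\eta\eta}-D\Phi_\eta^2-\Phi_\theta\geq c\,\big(M+\theta^{-11/10}\big).
$$
\end{lemma}

\begin{proof}
Differentiation gives
$$
H=\frac{\theta^{-4/5}}{2D}\Big(\frac{3z^2}{5\la z\ra}-\frac{\la z\ra-1}5-\frac{z^2}{2\la z\ra^2}\Big)-\frac{1-\la z\ra^{-3}}{2\theta}+\frac{\theta^{-11/10}}{10}.
$$
The bracket equals $\vartheta^2(4\la z\ra+5)/10$. The middle term is bounded in size by $3\vartheta/(2\theta)\leq\varepsilon M+C_\varepsilon\theta^{-6/5}$, and is absorbed by the other two.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-mult}]
{\sl Step 1: the divergence.} We have $\bar u^V=1/\bar u^U=(NV/U)^{1/2}e^a$. Define $\delta$ by
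$$
u^V=\sqrt{1+b^2}\,e^\delta\,\bar u^V,\qquad u^U=\sqrt{1+b^2}\,e^{-\delta}\,\bar u^U ,
$$
so that $\Gamma^2-1=(1+b^2)\sinh^2\delta+b^2$. Write $\del_+:=\del_A$ and $\del_-:=\del_B$, that is, $2\del_\pm=\del_\theta\pm\del_\eta$. Since $K\Phi_\eta=(1-K)a$,
\begin{align*}
P_\pm&:=-2w^{-1}e^{\mp2a}\del_\mp F_\pm=e^{\mp a}\big((1-K)(1\pm a)-K\Phi_\theta+a_\eta\mp a_\theta\big),\\
\widetilde P_\pm&:=2w^{-1}(F_\pm+\del_\pm F_\pm)=e^{\pm a}\big(1+K\pm(1-K)a+K\Phi_\theta+a_\eta\pm a_\theta\big).
\end{align*}
Let $J_\pm:=J[F_\pm\del_\pm]$, so that $J=J_++J_-$. For $X^V=NVF_+$ we have $\del_VX^V-2\alpha X^V/V=F_++\del_AF_+$. Hence \eqref{null} and \eqref{mult} give
\begin{equation}\label{pm}
4\dv J_\pm=w\rho\Big[(1+b^2)\big((1-K)\widetilde P_\pm-(1+K)e^{\mp2\delta}P_\pm\big)+2Kb^2\widetilde P_\pm\Big]-\mathcal R_\pm,
\end{equation}
where
$$
\mathcal R_+=4(1-\alpha)(1+K)NF_+\,\rho b^2+2NF_+T^\perp U/r,\qquad\mathcal R_-=-2F_-T^\perp U/r .
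$$

{\sl Step 2: the sign.} By \eqref{sizes},
\begin{align*}
\tfrac12(P_++P_-)&=(1-K)(1-\tfrac12a^2)-K\Phi_\theta+a_\eta+O(\theta^{-6/5}),\\
\tfrac12(\widetilde P_++\widetilde P_-)&=(1+K)(1+\tfrac12a^2)+(1-K)a^2+K\Phi_\theta+a_\eta+O(\theta^{-6/5}),
\end{align*}
and $P_+-P_-=O(\theta^{-4/5})$. Therefore
\begin{align*}
(1-K)(\widetilde P_++\widetilde P_-)-(1+K)(P_++P_-)&=4\big((1-K)a^2+K\Phi_\theta-Ka_\eta\big)+O(\theta^{-6/5})\\
&=-4KH+O(\theta^{-6/5}).
\end{align*}
Next, using $|\sinh2\delta|\leq2|\sinh\delta|+2\sinh^2\delta$,
\begin{align*}
(e^{-2\delta}-1)P_++(e^{2\delta}-1)P_-&=2(P_++P_-)\sinh^2\delta-(P_+-P_-)\sinh2\delta\\
&\geq c\sinh^2\delta-C\theta^{-8/5}.
\end{align*}
Add the two identities \eqref{pm}. By Lemma~\ref{lem-heat}, the coefficient of $w\rho(1+b^2)$ is at most $-c(M+\sinh^2\delta)$.

The remaining coefficient of $w\rho b^2$ is
$$
4(1+K)\big(K-(1-\alpha)N\big)+O(N\theta^{-2/5}).
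$$
It is at most $-cN$, since $(1-\alpha)N\geq\max(1,N/2)$.

Finally, if $d\geq2$, then $N$ is bounded below by a constant larger than $1$, so $NF_+\geq F_-$ for $R_*$ large. Hence the terms in $T^\perp$ have a non-positive sum, and $X^V\geq X^U$. This proves \eqref{diss}.

{\sl Step 3: the comparison flow.} We have $|X|=w\sqrt{NUV}=V^\alpha e^{K(\theta+\Phi)}$, whence
\begin{equation}\label{fbar}
\bar f:=w\bar\rho\,\Vcal=(r/V)^{d-1}e^{-\Phi}.
\end{equation}
At fixed $t$ we have $d\eta/dr=(NV+U)/(2NUV)$, and thus
$$
\bar S^0\,dx=\bar f\;\frac{NVe^a+Ue^{-a}}{NV+U}\;d\eta\,d\omega .
$$
Let $L=L(t)$. If $d\geq2$, then $L\leq A\leq L+C$. If $d=1$, the same holds for $\max(A,B)$. In both cases
\begin{equation}\label{slice}
\theta\geq L/2,\qquad|\theta-L|\leq|\eta|+C .
\end{equation}
Now $\theta^{1/5}(\la z\ra-1)\geq c\min(\eta^2/\theta,\,|\eta|\theta^{-2/5})$. Treating $|\eta|\leq L$ and $|\eta|\geq L$ separately, we find
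$$
\bar s_t\leq C\exp(-c|\xi|^{3/5}).
$$
For fixed $\xi$ we have $\theta/L\to1$, $z\to0$, $a\to0$, and $(r/V)^{d-1}\to c_0$, so $\bar s_t\to c_0G(\xi)$. We conclude by dominated convergence.
\end{proof}

For a current $W$, let $\wh W^\theta,\wh W^\eta,\wh W^\omega$ be the components of $\Vcal W$ in the coordinates $(\theta,\eta,\omega)$. Then
$$
\Div W:=\Vcal\dv W=\del_\theta\wh W^\theta+\del_\eta\wh W^\eta+\dv_\omega\wh W^\omega .
$$
We define the normalized density, the dissipation, and an error density by
$$
f:=w\rho\,\Vcal,\qquad\Dcal:=f\,(\Gamma^2-1+Nb^2),\qquad Z:=\theta^{-3/5}f+(f\Dcal)^{1/2}+\Dcal .
$$
We work in the region $\Bcal:=\{\theta\geq\Theta_0,\ |z|\leq2\}$. For $\Theta_0$ large it lies in $\mathcal K\cap\{t>t_0\}$, and it avoids the axis if $d\geq2$. In the latter case the relevant angular scale is
$$
h:=\frac{\sqrt{NUV}}r=\frac{\sqrt N}{\sinh\big(\frac12\ln(V/U)\big)}.
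$$
It satisfies $h\leq e^{-c\theta}$ in $\Bcal$. Indeed, $\ln(V/U)=e^A-B$ when $\alpha=1/2$. When $0<\alpha<1/2$, we have $\ln(V/U)=(N-1)\theta+(N+1)\eta-N\ln N$, so that in $\Bcal$
\begin{equation}\label{h}
\ln h=-\tfrac12\big((N-1)\theta+(N+1)\eta\big)+O(1),\qquad\nabla_{\theta,\eta}\ln h=O(1).
\end{equation}

\begin{lemma}[Reduced equations]\label{lem-red}
Let $I:=K^{-1}(J_--J_+)-aJ$. In $\Bcal$ we have
\begin{align}
&\wh J^\theta=f+O(Z),&&\wh J^\eta=af+O(Z),&&\wh J^\omega=O(hZ),&&\Div J=O(Z),\label{redJ}\\
&\wh I^\theta=O(Z),&&\wh I^\eta=f+O(Z),&&\wh I^\omega=O(hZ),&&\Div I=-\Phi_\eta f+O(Z).\label{redI}
\end{align}
If $0<\alpha<1/2$ and $Y=x^i\del_j-x^j\del_i$, then the current $W^\mu:=K^{-1}wh\,T^{\mu\nu}Y_\nu$ satisfies
\begin{equation}\label{redY}
\wh W^\theta,\ \wh W^\eta,\ \Div W=O(Z),\qquad\wh W^\omega=h\big(f\,Y(\omega)+O(Z)\big).
\end{equation}
\end{lemma}

\begin{proof}
The quantities $f\,|(1+b^2)e^{\pm2\delta}-1|$, $fb\Gamma$, $fNb^2$, and $fa^2$ are $O(Z)$. From $2J_+^\mu=T^{\mu U}NVF_+$ and $2J_-^\mu=T^{\mu V}UF_-$ we obtain
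$$
\wh J_\pm^A=\tfrac12(1\mp K)e^af+O(Z),\qquad\wh J_\pm^B=\tfrac12(1\pm K)e^{-a}f+O(Z),\qquad\wh J^\omega_\pm=O(hfb\Gamma).
$$
In $\Bcal$ we have $P_\pm=1-K+O(\theta^{-4/5})$ and $\widetilde P_\pm=1+K\pm2a+O(\theta^{-4/5})$, and also $NU/r\leq h^2$ if $d\geq2$. Thus \eqref{pm} gives
$$
\Div J_\pm=\pm\tfrac12(1-K)af+O(Z).
$$
With \eqref{sizes}, these relations imply \eqref{redJ} and \eqref{redI}.

The components in \eqref{redY} follow from $|u\cdot Y|\leq rb$ and $u^A,u^B=O(\Gamma/(rh))$. Since $Y$ is a Killing field,
$$
\Div W=\wh W^\theta\del_\theta\ln(wh)+\wh W^\eta\del_\eta\ln(wh),
$$
which is $O(Z)$ by \eqref{h}.
\end{proof}

\section{Gaussian limit of the weighted energy}\label{sec-weak}

In this section and the next, $\iiint$ refers to $d\theta d\eta d\omega$. Constants may depend on the solution and on fixed test functions.

\begin{lemma}[Uniform bounds]\label{lem-bounds}
We have
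\begin{equation}\label{bounds}
\iiint\big(|\Div J|+Mf+\Dcal\big)<\infty,\qquad\sup_\Theta\iiint_{\Theta\leq\theta\leq\Theta+1}f<\infty,
\end{equation}
and, as $\Theta\to\infty$,
\begin{equation}\label{Z}
\iiint_{\Theta\leq\theta\leq4\Theta}Z=o(\Theta^{1/2}).
\end{equation}
\end{lemma}

\begin{proof}
The first bound follows from \eqref{balance}, \eqref{diss}, and $J^0\geq0$. Next apply \eqref{balance} to $\kappa(\theta)X$, where $\kappa$ decreases linearly from $1$ to $0$ across $[\Theta,\Theta+1]$. This bounds the integral of $\wh J^\theta$ over that layer. Lemma~\ref{lem-comp}, with $n=-\nabla\theta$, gives
$$
\wh J^\theta=\big((1+K)\Gamma\lambda-K\big)f\cosh a\geq\tfrac12(1-K)f ,
$$
and the second bound follows. Finally, \eqref{Z} follows from the Cauchy--Schwarz inequality, since $\iiint_{\theta\geq\Theta}\Dcal\to0$.
\end{proof}

Fix $\varphi\in C_c^\infty(\RR)$, which we evaluate at $\xi:=\eta/\sqrt\theta$, and let
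$$
\mathcal T_\Theta:=\{\Theta\leq\theta\leq4\Theta,\ \xi\in\operatorname{supp}\varphi\}.
$$
We call $\psi\in C^1(\Sp)$ {\sl $\Theta$-regular} if $|\psi|\leq1$ and
$$
h\,|\nabla\psi|\leq1/\theta\qquad\text{on }\mathcal T_\Theta\cup\big(\Bcal\cap\{\theta\geq2\Theta\}\big).
$$
A fixed $\psi$ with $|\psi|\leq1$ is $\Theta$-regular for large $\Theta$. We will also need functions that oscillate faster and faster as $\Theta\to\infty$.

\begin{theorem}[Weak Gaussian law]\label{thm-weak}
There is a finite measure $\sigma\geq0$ on $\Sp$, independent of $\varphi$, such that as $\Theta\to\infty$, uniformly over $\Theta$-regular $\psi$,
\begin{equation}\label{tube}
\iiint_{\mathcal T_\Theta}|\Div(\varphi\psi J)|=o(1),
\end{equation}
and, uniformly for almost every $\theta\in[\Theta,4\Theta]$,
\begin{equation}\label{weak}
\iint\varphi\psi\,\wh J^\theta\,d\eta d\omega=\la G,\varphi\ra\la\sigma,\psi\ra+o(1).
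\end{equation}
\end{theorem}

\begin{proof}
{\sl Step 1: the angular distribution.} Let $\chi=\chi(z)\geq0$ be smooth, equal to $1$ for $|z|\leq1$, and supported in $|z|<2$. On the support of $\chi'$ we have $M\geq c\theta^{-4/5}$. There, by \eqref{redJ},
$$
|\wh J^\theta\del_\theta z+\wh J^\eta\del_\eta z|\leq C\big(\theta^{-1}f+\theta^{-3/5}Z\big)\leq C(Mf+\Dcal).
$$
Hence, for $\theta\geq2\Theta$,
$$
|\Div(\chi\psi J)|\leq C\big(|\Div J|+Mf+\Dcal+Z/\theta\big).
$$
The right-hand side is integrable, by \eqref{bounds} and a dyadic summation of \eqref{Z}. So $\iint\chi\psi\wh J^\theta d\eta d\omega$ has a limit as $\theta\to\infty$. This limit is a positive linear functional of $\psi$, and defines $\sigma$. The same estimate gives, uniformly in $\psi$,
\begin{equation}\label{angular}
\iint\chi\psi\,\wh J^\theta\,d\eta d\omega=\la\sigma,\psi\ra+o(1),\qquad\theta\geq2\Theta .
\end{equation}

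{\sl Step 2: slow variation.} On $\mathcal T_\Theta$ we have $a=\eta/(2\theta)+O(\theta^{-7/10})$, so
$$
\wh J^\theta\del_\theta\xi+\wh J^\eta\del_\eta\xi=\theta^{-1/2}\Big(\wh J^\eta-\frac\eta{2\theta}\wh J^\theta\Big)=O(\theta^{-1/2}Z).
$$
Thus $|\Div(\varphi\psi J)|\leq C(|\Div J|+\theta^{-1/2}Z)$, and \eqref{tube} follows from Lemma~\ref{lem-bounds}. In particular, the left-hand side of \eqref{weak} varies by $o(1)$ over $[\Theta,4\Theta]$. It suffices to compute one of its averages.

{\sl Step 3: the average.} The function
$$
\zeta(\xi):=\frac1{G(\xi)}\int_{-\infty}^\xi G\,\big(\varphi-\la G,\varphi\ra\big)
$$
solves Stein's equation $\zeta'-\xi\zeta/(2D)=\varphi-\la G,\varphi\ra$. The Gaussian tail bound shows that $\zeta$, $\xi\zeta$, and $\zeta'$ are bounded. Choose $\beta\geq0$ in $C_c^\infty(2,4)$ of integral one, put $\beta_\Theta:=\Theta^{-1}\beta(\theta/\Theta)$, and test \eqref{redI} with
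$$
\Psi:=\beta_\Theta\,\sqrt\theta\;\zeta(\xi)\,\chi(z)\,\psi(\omega).
$$
The functions $\Psi$, $\Psi_\theta$, $\Psi_\eta$, and $h\nabla_\omega\Psi$ are $O(\Theta^{-1/2})$. By \eqref{Z},
$$
\iiint f\,(\Psi_\eta-\Phi_\eta\Psi)=o(1).
$$
On the other hand,
\begin{align*}
\Psi_\eta-\Phi_\eta\Psi&=\beta_\Theta\psi\Big(\chi\Big(\zeta'-\frac{\xi\zeta}{2D\la z\ra}\Big)+\theta^{-1/10}\zeta\chi'\Big)\\
&=\beta_\Theta\psi\Big(\chi\big(\varphi-\la G,\varphi\ra\big)+O(\vartheta)\Big).
\end{align*}
Since $\vartheta=\theta^{2/5}M^{1/2}$, the Cauchy--Schwarz inequality and \eqref{bounds} give $\iiint\beta_\Theta f\vartheta=O(\Theta^{-1/10})$. For large $\Theta$ we have $\chi\varphi=\varphi$. Replacing $f$ by $\wh J^\theta$ costs $o(1)$, so
$$
\iiint\beta_\Theta\,\varphi\psi\,\wh J^\theta=\la G,\varphi\ra\iiint\beta_\Theta\,\chi\psi\,\wh J^\theta+o(1).
$$
We conclude by \eqref{angular}.
\end{proof}

\begin{corollary}[Gaussian law on time slices]\label{cor-slices}
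Let $j_t$ be the density of $J^0(t)\,dx$ in the variables $(\xi_t,\omega)$. Then $j_t\,d\xi d\omega$ converges weakly-$*$ to $G\,d\xi\otimes\sigma$ as $t\to\infty$.
\end{corollary}

\begin{proof}
Fix $\varphi$ and $\psi$, and take $\Theta=L(t)/2$. Let $\kappa(\theta)$ increase linearly from $0$ to $1$ across $[\Theta,\Theta+1]$. By \eqref{slice}, at any time $t'$ we have $\theta=L(t')+O(\sqrt\theta)$ on the support of $\varphi(\xi)$. So, for large $t$, the part of the support of $\kappa\varphi$ before time $t$ lies in $\mathcal T_\Theta$ and contains the support of $\kappa'\varphi$. The divergence theorem for $\kappa\varphi\psi J$, with \eqref{tube} and \eqref{weak}, gives
$$
\int\varphi\psi\,J^0(t)\,dx=\iiint\kappa'\varphi\psi\,\wh J^\theta+o(1)=\la G,\varphi\ra\la\sigma,\psi\ra+o(1).
$$
Finally, $\varphi(\xi)-\varphi(\xi_t)\to0$ uniformly on the slice, and $\int J^0(t)\,dx$ is bounded.
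\end{proof}

\section{Strong convergence of the entropy}\label{sec-strong}

Let $\sigma_{\rm ac}$ be the density of the absolutely continuous part of $\sigma$, and set
$$
m:=c_0^{1-q}\,\sigma_{\rm ac}^{\,q}\in L^{1+K}(\Sp).
$$
Entropy is a concave function of energy, so persistent oscillations would make $\Scal_\infty$ smaller than $\int m$. We exclude them with the following inequality.

\begin{lemma}\label{lem-necas}
Let $B_s$ be the ball of radius $s$ about the origin in $\RR^{d+1}$. Suppose that $\nabla f=\dv\mathbf F+\mathbf f$ in $B_3$, where the scalar $f$, the matrix $\mathbf F$, and the vector $\mathbf f$ are integrable. Let $\phi\in C^2_c(B_2)$ have integral one. Then
$$
\int_{B_2}\Big|f-\int f\phi\Big|^q\leq C\,\varepsilon^q,\qquad\varepsilon:=\|\mathbf F\|_{L^1(B_3)}+\|\mathbf f\|_{L^1(B_3)},
$$
where $C$ depends only on $d$, $q$, and $\|\phi\|_{C^2}$.
\end{lemma}

\begin{proof}
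After mollification and truncation, we may assume that all functions are smooth, that $\mathbf F$ and $\mathbf f$ are supported in $B_3$, and that the equation holds in $B_{5/2}$. Let $f_1$ be the Newtonian potential of $\dv(\dv\mathbf F+\mathbf f)$. The Calder\'on--Zygmund weak $(1,1)$ inequality gives $|\{|f_1|>s\}\cap B_3|\leq C\varepsilon/s$. Since $q<1$, it follows that $\int_{B_3}|f_1|^q\leq C\varepsilon^q$.

Moreover, $f_1$ is a sum of derivatives of order at most two of functions of size $O(\varepsilon)$ in $L^1(B_3)$. Thus $\int f_1\phi=O(\varepsilon)$. The field $\nabla(f-f_1)$ is harmonic in $B_{5/2}$, where it is a sum of derivatives of order at most three of such functions. By the mean value property it is uniformly $O(\varepsilon)$ in $B_2$. The result follows.
\end{proof}

\begin{lemma}[No loss of entropy]\label{lem-lower}
If $\alpha<1/2$, then $\Scal_\infty\geq\int_\Sp m\,d\omega$.
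\end{lemma}

\begin{proof}
By \eqref{Z} there is a sequence $\Theta\to\infty$ along which
\begin{equation}\label{good}
\int\bar Z\,d\eta=o(\Theta^{-1/2}),\qquad\bar Z(\eta):=\iint_{|\theta-\Theta|\leq3}Z\,d\theta d\omega .
\end{equation}
Fix $n\geq1$ and a function $\phi\geq0$ in $C_c^\infty(0,1)$ of integral one. On $\Sp$ we use the smoothing kernel $k_\varepsilon(\omega_0,\omega):=c_\varepsilon\phi(|\omega-\omega_0|/\varepsilon)$, normalized to have integral one in each variable. For $|\xi_0|\leq n$, set $\eta_0:=\xi_0\sqrt\Theta$ and $h_0:=h(\Theta,\eta_0)$, and define the local average
$$
[F](\xi_0,\omega_0):=\iiint F\;\phi(\theta-\Theta)\,\phi(\eta-\eta_0)\,k_{h_0}(\omega_0,\omega).
$$
When $d=1$ the kernel $k_{h_0}$ is replaced by $1$.

{\sl Step 1: the local averages.} We claim that
\begin{equation}\label{averages}
\sqrt\Theta\,[f]-G(\xi_0)\,k_{h_0}\sigma\to0\qquad\text{in }L^1([-n,n]\times\Sp).
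\end{equation}
Choose $\varphi\in C_c^\infty(n+1,n+2)$ with $\la G,\varphi\ra=1$. Let $\psi:=k_{h_0}\psi_0$, where $|\psi_0|\leq1$, so that $|\nabla\psi|\leq C/h_0$. By \eqref{h}, we have $h/h_0\leq Ce^{-\sqrt\Theta}$ on $\mathcal T_\Theta$ and $h/h_0\leq e^{-c\theta}$ on $\Bcal\cap\{\theta\geq2\Theta\}$. Hence $\psi$ is $\Theta$-regular for large $\Theta$. All errors below are uniform in $\xi_0$ and $\psi_0$.

For $\eta_0\leq\eta\leq(n+3)\sqrt\Theta$, let
$$
\mathcal E(\eta):=\iint\wh I^\eta\,\phi(\theta-\Theta)\,\psi\,d\theta d\omega .
$$
On the domain of integration, $h\leq Ch_0$ and $\Phi_\eta=\eta/(2D\Theta)+O(\Theta^{-7/10})$. Thus \eqref{redI} gives
$$
\mathcal E'=-\frac\eta{2D\Theta}\,\mathcal E+O(\bar Z).
$$
By \eqref{good}, $\sqrt\Theta\,\mathcal E(\eta)=c_1G(\eta/\sqrt\Theta)+o(1)$ uniformly on this interval, for some number $c_1$ independent of $\eta$. Since $\wh I^\eta=\wh J^\theta+O(Z)$, formula \eqref{weak} identifies this number:
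$$
c_1=\int\mathcal E(\eta)\,\varphi(\eta/\sqrt\Theta)\,d\eta+o(1)=\la\sigma,\psi\ra+o(1).
$$
Integrating $\mathcal E$ against $\phi(\eta-\eta_0)$ instead, we find
$$
\int_\Sp\big(\sqrt\Theta\,[f]-G(\xi_0)\,k_{h_0}\sigma\big)\psi_0\,d\omega_0=o(1)+O\Big(\sqrt\Theta\int_{\eta_0}^{\eta_0+1}\bar Z\,d\eta\Big).
$$
Take the supremum over $\psi_0$ and integrate in $\xi_0$. The last term contributes $O(\int\bar Z\,d\eta)$, and \eqref{averages} follows.

{\sl Step 2: small scales.} Near $(\Theta,\eta_0,\omega_0)$ we use the coordinates $\theta-\Theta$, $\eta-\eta_0$, and normal coordinates on $\Sp$ centered at $\omega_0$, divided by $h_0$. On the ball $B_3$, the functions $(h/h_0)^{\pm1}$ are bounded in $C^1$. The rotation fields are divergence-free on $\Sp$ and span its tangent spaces. Combining \eqref{redJ}, \eqref{redI}, and \eqref{redY} with coefficients bounded in $C^1$, we therefore obtain
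$$
\nabla f=\dv\mathbf F+\mathbf f\quad\text{in }B_3,\qquad|\mathbf F|+|\mathbf f|\leq C\big(Z+|a|f\big).
$$
The kernel defining $[\,\cdot\,]$ is supported in $B_2$ and bounded in $C^2$. Lemma~\ref{lem-necas} gives
$$
\big|[f^q]-[f]^q\big|\leq\big[\,|f-[f]|^q\,\big]\leq C\,(Z^\sharp)^q,
$$
where $Z^\sharp(\xi_0,\omega_0)$ is the integral of $Z+|a|f$ over $B_3$ in these coordinates. By Fubini's theorem, \eqref{bounds}, and \eqref{good},
$$
\iint\sqrt\Theta\,Z^\sharp\,d\xi_0d\omega_0\leq C\iiint_{|\theta-\Theta|\leq3}\big(Z+|a|f\big)\to0 .
$$
With \eqref{averages} and H\"older's inequality, this shows that
\begin{equation}\label{powers}
\Theta^{q/2}[f^q]-\big(G(\xi_0)\,k_{h_0}\sigma\big)^q\to0\qquad\text{in }L^1([-n,n]\times\Sp).
\end{equation}

{\sl Step 3: the entropy flux.} Since $u^Au^B\geq1/(NUV)$, we have $u^\theta\geq(NUV)^{-1/2}=w/|X|$. This means that $\wh S^\theta\geq f^q\bar f^{1-q}$. Test the entropy inequality with $\int_{-\infty}^{\theta-\Theta}\phi$ up to a time $t$, and let $t\to\infty$. We obtain
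$$
\Scal_\infty\geq\iiint\phi(\theta-\Theta)\,\wh S^\theta\geq\int_{-n}^n\!\int_\Sp\sqrt\Theta\,\big[f^q\bar f^{1-q}\big]\,d\omega_0d\xi_0 .
$$
By \eqref{fbar}, $\sqrt\Theta\,\bar f=c_0G(\xi_0)(1+o(1))$ on the support of the kernel. As $h_0\to0$, Lebesgue's differentiation theorem gives $k_{h_0}\sigma\to\sigma_{\rm ac}$ almost everywhere. Hence \eqref{powers} and Fatou's lemma yield
$$
\Scal_\infty\geq\int_{-n}^nG\,d\xi\;\int_\Sp m\,d\omega .
$$
It remains to let $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm-gauss} and \ref{thm-crit}]
Let $s_t$ be the density of $S^0(t)\,dx$ in the variables $(\xi_t,\omega)$, and put $\ell_t:=(j_t/G)^q$. By \eqref{weighted}, $\ell_t$ is bounded in $L^{1+K}(G\,d\xi d\omega)$. By \eqref{comp}, Theorem~\ref{thm-mult}, and H\"older's inequality,
\begin{equation}\label{final}
Q^qs_t-c_0^{1-q}\,\ell_t\,G\to0\qquad\text{in }L^1(\RR\times\Sp).
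\end{equation}
Given any sequence of times tending to infinity, extract a subsequence along which $\ell_t$ generates a Young measure $\nu=\nu_{\xi,\omega}$. Corollary~\ref{cor-slices} and lower semicontinuity give
$$
\la\nu,\ell^{1+K}\ra\,G\,d\xi d\omega\leq G\,d\xi\otimes\sigma .
$$
We take absolutely continuous parts and apply Jensen's inequality:
\begin{equation}\label{jensen}
\la\nu,\ell\ra\leq\la\nu,\ell^{1+K}\ra^q\leq\sigma_{\rm ac}^{\,q}\qquad\text{almost everywhere.}
\end{equation}
Since $Q\geq1$, the family $s_t$ is weakly precompact in $L^1$, and its weak limits are bounded by $G\,m$.

The rapidity of $\bar u$ is
\begin{equation}\label{rap}
\tfrac12\ln(NV/U)+a=\artanh(r/t)+\tfrac12\ln N+a=\alpha\ln t+\eta+O(1).
\end{equation}
It differs from $y$ by at most the hyperbolic distance $\operatorname{arcosh}\Gamma$ between $u$ and $\bar u$, which is tight by Lemma~\ref{lem-adm}. Hence $(y-\alpha\ln t)/\sqrt L-\xi_t\to0$ in probability. For $\alpha=1/2$ this proves Theorem~\ref{thm-crit}.

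Now let $\alpha<1/2$. By Lemma~\ref{lem-lower}, \eqref{final}, and \eqref{jensen},
$$
\int m\leq\Scal_\infty=\lim\iint s_t\leq\lim\iint Q^qs_t=c_0^{1-q}\iint\la\nu,\ell\ra\,G\leq\int m .
$$
Equality holds throughout, and hence also in \eqref{jensen}. By strict convexity, $\nu$ is the Dirac mass at $\sigma_{\rm ac}^{\,q}$. Therefore $\ell_t\to\sigma_{\rm ac}^{\,q}$ in $L^1(G\,d\xi d\omega)$. We also obtain $\iint(Q^q-1)s_t\to0$.

With \eqref{final}, these two facts give $s_t\to G\,m$ in $L^1$, which is part (1). They also give $Q\to1$, and thus $\Gamma\to1$, in probability. By \eqref{rap} this is part (2). Part (3) follows because $G$ has variance $2D$ and $L/\ln t\to1-2\alpha$. The limits do not depend on the subsequence, so the proof is complete.
\end{proof}

\section{Limits of the Lax--Friedrichs scheme}\label{sec-LF}

Let $\mathcal C$ be the closed convex hull of the pairs $(T,S)$ associated with fluid states. By a {\sl dissipative solution} we mean a pair $(T,S)$ that satisfies the two relations in Definition~\ref{def} and whose spacetime mollifications take values in $\mathcal C$. Here $T(t)$ is a bounded family of finite measures, and $S(t)$ is bounded in $L^{1+K}$.

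\begin{theorem}[Dissipative solutions]
For all $d\geq1$ and all data as in Definition~\ref{def}, a dissipative solution exists. Theorem~\ref{thm-ent}, part (1) of Theorem~\ref{thm-shell}, and Corollary~\ref{cor-slices} hold for every dissipative solution, in their respective ranges of $K\leq1/d$. In the last of these statements, $\sigma\neq0$.
\end{theorem}

\begin{proof}
We have $T^{0i}/T^{00}=(1+K)v^i/(1+K|v|^2)$. Hence $(\rho,u)\mapsto T^{0\nu}$ is a bijection from the non-vacuum states onto the open future cone. On a grid of mesh $\varepsilon$ and time step $\varepsilon/d$, start from the cell averages of $T^{0\nu}$ and set
$$
(T^{0\nu})_j^{\rm new}:=\frac1{2d}\sum_{i=1}^d\sum_\pm\big(T^{0\nu}\mp T^{i\nu}\big)_{j\pm e_i}.
$$
Each summand is the current $J[n]$ of a null vector $n=(1,\pm e_i)$, so it is future timelike or zero. The new state is thus well defined.

If the new state is not the vacuum, choose the constant vector $X$ for which it equals $(\bar\rho,\bar u)$. By \eqref{comp}, $(1+K)S_n\leq J[X]_n+K\bar S_n$. Averaging this inequality over the $2d$ neighbors gives
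$$
\frac1{2d}\sum_{i=1}^d\sum_\pm\big(S^0\mp S^i\big)_{j\pm e_i}\leq(S^0)^{\rm new}_j .
$$
This is trivial if the new state is the vacuum. The same argument with $n=(1,0)$ shows that the initial averaging does not decrease the entropy of any cell. Conservation of energy bounds $T$ in $L^\infty_tL^1_x$ and $S$ in $L^\infty_tL^{1+K}_x$. The discrete relations are linear in $(T,S)$ and consistent with \eqref{euler}. Any weak-$*$ limit as $\varepsilon\to0$ is therefore a dissipative solution.

We turn to the asymptotic statements. The causality of $S$ and $J$, the inequality $S_n\leq(J_n)^q(\bar S_n)^{1-q}$, the signs of $T^{rr}$ and $T^\perp$, and the inequality $\dv J\leq0$ are closed convex conditions on $(T,S)$. So they hold on $\mathcal C$. If $\alpha\leq1/2$, then $dK<1$, and both $\rho=-T^\mu{}_\mu/(1-dK)$ and $\rho\,u\otimes u$ are linear functions of $T$. Hence $f$ and $\Dcal$ are linear in $T$, and $Z$ is concave and homogeneous of degree one. It follows that \eqref{diss}, \eqref{redJ}, \eqref{redI}, and the lower bound on $\wh J^\theta$ also hold on $\mathcal C$.

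Consequently, mollifications of the solution satisfy \eqref{bounds} and
$$
\int(S^0)^{1+K}(\bar S^0)^{-K}dx\leq\int J^0(t)\,dx\leq CE
$$
uniformly, after increasing $R$ slightly. These bounds pass to the limit away from the axis. The proof of part (1) in Section~\ref{sec-stiff} involves only the function $S$ and is unchanged. The proofs of Theorem~\ref{thm-weak} and Corollary~\ref{cor-slices} only test the equations away from the axis. With smooth cutoffs, they apply when $f$, $\Dcal$, and $Z$ are measures.

Finally, suppose $\sigma=0$. Since $\bar s_t$ is tight and $\int J^0dx$ is bounded, H\"older's inequality would give $\Scal(t)\to0$. This contradicts the second law.
\end{proof}

\end{document}
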